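# Size-minimizing currents: existence for $C^1$ boundaries in codimension one, and generic nonexistence for rectifiable boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** The size of an integral current is its area counted without multiplicity. Minimizing size with a prescribed boundary is the standard model of soap films by currents. Existence of a minimizer has been open even for smooth closed curves in $\mathbb R^3$. We prove that every closed oriented $C^1$ submanifold of codimension two in $\mathbb R^n$ bounds a size-minimizing integral current. The proof also covers anisotropic energies and many fractal boundaries. For general integral boundaries we prove that the answer is negative: whenever $2\le m<n$, a generic integral $(m-1)$-cycle in $\mathbb R^n$ bounds no size minimizer. A generic Lipschitz loop in $\mathbb R^3$ is a Jordan curve that bounds none.

## 1. Introduction

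One aim of Harrison's calculus of differential chains [13] is to treat soap films as chains, with a boundary operator and good compactness properties, while allowing triple junctions. The classical form of this aim is the Plateau problem for size.

All currents in this paper have compact support. A *rectifiable $m$-current* $T$ is given by an oriented $m$-rectifiable set $E$ and an integrable multiplicity $\theta:E\to\mathbb Z\setminus\{0\}$. Its mass and size are
$$\mathbf M(T)=\int_E|\theta|\,d\mathcal H^m,\qquad \mathbf S(T)=\mathcal H^m(E).$$
A *cycle* is an integral current with zero boundary. A *filling* of a cycle $B$ is an integral current $T$ with $\partial T=B$.

**Problem.** Does a given cycle have a filling of least size?

Fillings of least mass exist by the Federer–Fleming compactness theorem, but they have no triple junctions. Size permits such junctions. The difficulty is that size does not control multiplicity, so a minimizing sequence may have unbounded mass.

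### Previous results

- Morgan [17] proved existence in codimension one when the boundary is a smooth submanifold of the boundary of a convex body. To my knowledge, this is the best previous result on the problem as stated.
- De Pauw and Hardt [9] studied the intermediate energies $\int|\theta|^q$, $0<q\le1$, and obtained generalized minimizers.
- There are general existence theorems for *sets* of least area. They use Čech homology (Reifenberg [18], De Pauw [8], Fang [10]), linking conditions (Harrison–Pugh [14], De Lellis–Ghiraldin–Maggi [7]), or covering spaces (Brakke [3], Tissot [20]). The infima for sets and for currents are compared in [8, 11]. These theorems do not show that a minimizing set carries a filling of finite mass.

The problem is recorded as open in [4, 5, 10, 11]. Both [5] and [10] stress that it is open for a smooth curve in $\mathbb R^3$.

### New results

**Theorem 1.** *Let $n\ge3$. Let $\Gamma\subset\mathbb R^n$ be a compact oriented embedded $(n-2)$-dimensional $C^1$ submanifold without boundary, not necessarily connected. Then $[\![\Gamma]\!]$ has a filling of least size.*

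In particular, every $C^1$ knot or link in $\mathbb R^3$ bounds a size minimizer. By the known regularity theory [17, 19], its support has only the soap-film singularities of Plateau's laws away from $\Gamma$.

Theorem 1 is a special case of the next result. Let $\Phi:\mathbb R^n\times\mathbb R^n\to[0,\infty)$ be continuous. Assume that each $\Phi(x,\cdot)$ is a norm, comparable to the Euclidean norm uniformly in $x$. For an $(n-1)$-rectifiable set $E$ with unit normal $\nu$, put
$$\mathcal A(E)=\int_E\Phi(x,\nu)\,d\mathcal H^{n-1}.$$
For a current $T$ as above, put $\mathbf S_\Phi(T)=\mathcal A(E)$.

**Theorem 2.** *Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be a bounded open set with $C^1$ boundary $M$, and let $\Sigma\subset M$ be any Borel set, with the orientation of $M$. Then $\mathbf S_\Phi$ attains its minimum among rectifiable currents $T$ with $\partial T=\partial[\![\Sigma]\!]$. Every minimizer satisfies*
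$$\int_E|\theta|^q\,d\mathcal H^{n-1}<\infty\qquad\text{for }1\le q<\tfrac32 .$$

Here $\partial[\![\Sigma]\!]$ may be fractal and may have infinite mass. By contrast, finite boundary mass alone does not give existence.

Let $\mathcal Z_{m,n}$ be the set of $(m-1)$-cycles of mass at most $1$ in the closed unit ball of $\mathbb R^n$, with the distance
$$d(B,B')=\inf\{\mathbf M(R):R\text{ is a filling of }B-B'\}.$$
Let $\mathcal X_n$ be the set of $1$-Lipschitz maps $\mathbb R/\mathbb Z\to\mathbb R^n$, with the uniform distance. Both spaces are complete. A property is *generic* if it holds on a dense $G_\delta$ set.

**Theorem 3.** *Let $2\le m<n$.*

*(a) A generic cycle in $\mathcal Z_{m,n}$ has no filling of least size.*

*(b) A generic element of $\mathcal X_n$ is a Jordan curve whose current has no filling of least size.*

*In both cases, mass tends to infinity along every size-minimizing sequence.*

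The case of smooth boundaries with $n-m\ge2$ is not settled here.

### Method

We first minimize over integer-valued functions with no integrability requirement. Compactness arguments of this kind are known [2, 20], and minimizers of the related lifting problem in [2] can fail to have bounded variation. The main new step is to show that our minimizers do have bounded variation. We fold the large values of a minimizer periodically onto the small ones and average over the phase. This is in the spirit of the averaging used by Dávila and Ignat [6] for liftings. It gives tail decay with every exponent below $3/2$, while finite mass needs only an exponent above $1$.

## 2. The relaxed problem

In Sections 2–4, $\mathcal H=\mathcal H^{n-1}$, and relations between rectifiable sets hold up to $\mathcal H$-null sets. We write $U(x,r)$ for an open ball, and $U_r=U(0,r)$. The symbols $|A|$, $P(A)$, $\partial^*A$ and $A^{(1)}$ denote the volume, perimeter, reduced boundary and set of density points of $A$.

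We identify a rectifiable $(n-1)$-current with the vector measure $\theta\nu\,\mathcal H\llcorner E$. Two such currents have the same boundary exactly when their difference is $Du$ for a compactly supported $u\in BV(\mathbb R^n;\mathbb Z)$ [12, 4.5.17].

A *labelling* is a measurable function $u:\mathbb R^n\to\mathbb Z$ that vanishes outside a bounded set and satisfies $\sum_jP(\{u=j\})<\infty$. By the coarea formula, every compactly supported $u\in BV(\mathbb R^n;\mathbb Z)$ is a labelling. We use three standard facts about Caccioppoli partitions.

**(F1)** The jump set $J_u=\bigcup_j\partial^*\{u=j\}$ satisfies $2\mathcal H(J_u)=\sum_jP(\{u=j\})$. On any rectifiable hypersurface with normal $\nu$, the function $u$ has integer traces $u^\pm$ almost everywhere, and they differ exactly on $J_u$ [1, Theorem 4.17]. If $\int_{J_u}(|u^+|+|u^-|)\,d\mathcal H<\infty$, then $u=\sum_j j1_{\{u=j\}}$ converges in $BV$, and $Du=(u^+-u^-)\nu\,\mathcal H\llcorner J_u$.

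**(F2)** On almost every line in a fixed direction, $u$ is piecewise constant. Its finitely many jumps occur at the points of $J_u$, and its one-sided values are the traces. (Apply [1, Theorem 3.108] to $\arctan u$.)

**(F3)** Consider a sequence of countable partitions of a ball, each ordered by decreasing volume, with bounded total perimeter. A subsequence converges in measure, piece by piece, to a partition with finite total perimeter [1, Theorem 4.19].

Fix a rectifiable current $T_0=\theta_0\nu\,\mathcal H\llcorner E_0$, with $\theta_0=0$ off $E_0$. For a labelling $u$, extend $\nu$ to a normal of $E_0\cup J_u$ and define
$$\theta_u=\theta_0+u^+-u^-,\qquad E(u)=\{\theta_u\ne0\},\qquad \mathcal E(u)=\mathcal A(E(u)).$$
We call $E(u)$ the *film* of $u$. If $u\in BV$, then $\mathcal E(u)=\mathbf S_\Phi(T_0+Du)$.

**Proposition 4.** *The functional $\mathcal E$ attains its minimum among all labellings.*

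*Proof.* Choose $R_0$ with $\operatorname{spt}T_0\subset U_{R_0}$. We first minimize among labellings that vanish outside $U_R$, where $R>R_0$.

**Step 1: compactness.** Let $(u_i)$ be a minimizing sequence. Since $J_{u_i}\subset E(u_i)\cup E_0$, the numbers $\mathcal H(J_{u_i})$ are bounded. Order the level sets of $u_i$ in $U_{2R}$ by decreasing volume. Call them $P^i_1,P^i_2,\dots$, with labels $a^i_1,a^i_2,\dots$; empty sets receive the label $0$. Note that $a_1^i=0$.

By (F3), after passing to a subsequence, the indicators of the $P_k^i$ converge almost everywhere to those of a partition $(P_k)$ with finite total perimeter. By a diagonal argument, we may also assume that each difference $a_k^i-a_l^i$ is either eventually constant or tends to infinity in absolute value.

The first alternative defines an equivalence relation on the indices. Let $\bar k$ be the least index equivalent to $k$. Define
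$$u=\lim_i(a_k^i-a_{\bar k}^i)\quad\text{on }P_k,$$
and put $u=0$ outside $U_{2R}$. This is a labelling that vanishes outside $U_R$. For all $x,y$ outside a Lebesgue null set, and all $a\in\mathbb Z$,
$$u(y)-u(x)\ne a\quad\Longrightarrow\quad u_i(y)-u_i(x)\neq a\ \text{ for all large }i. \tag{1}$$

**Step 2: lower semicontinuity.** Fix a vector $\xi\ne0$ and an open set $O$. Almost every line $l$ parallel to $\xi$ meets $E_0$ in finitely many points and satisfies (F2) for $u$ and all $u_i$. On such a line, orient all normals so that $\nu\cdot\xi>0$.

For each $z\in E(u)\cap O\cap l$, choose a short interval $(x,y)\subset O\cap l$ around $z$ that contains no other point of $E_0\cup J_u$. Choose these intervals disjoint, with endpoints outside all the exceptional null sets. Then $u(y)-u(x)\ne-\theta_0(z)$. By (1), for large $i$,
$$\sum_{z'\in(x,y)}\theta_{u_i}(z')=\theta_0(z)+u_i(y)-u_i(x)\ne0 .$$
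So $E(u_i)$ meets each of these intervals. Integrating over lines, by the area formula and Fatou's lemma, gives
$$\int_{E(u)\cap O}|\xi\cdot\nu|\,d\mathcal H\le\liminf_i\int_{E(u_i)\cap O}|\xi\cdot\nu|\,d\mathcal H. \tag{2}$$

We may assume that $\mathcal A\llcorner E(u_i)$ converges weakly to a measure $\tau$. Call a pair $(O,\xi)$, with $O$ a ball, *admissible* if $|\xi\cdot\zeta|\le\Phi(x,\zeta)$ for all $x\in O$ and all $\zeta$. Applying (2) to relatively compact open subsets of $O$ gives
$$\tau\ge|\xi\cdot\nu|\,\mathcal H\llcorner(E(u)\cap O).$$
By convexity and continuity, $\Phi(x,\zeta)$ is the supremum of $|\xi\cdot\zeta|$ over admissible pairs with rational data and $x\in O$. Hence $\tau\ge\mathcal A\llcorner E(u)$. Thus $\mathcal E(u)\le\lim\mathcal E(u_i)$.

**Step 3: removing the constraint.** Let $u_R$ be the minimizer just found, and put $f(r)=|\{u_R\ne0\}\setminus U_r|$. Since $\mathcal E(u_R)\le\mathcal E(0)$, the isoperimetric inequality bounds $f(R_0)$ independently of $R$.

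For almost every $r>R_0$, comparison with $u_R1_{U_r}$ gives $\mathcal H(J_{u_R}\setminus U_r)\le-Cf'(r)$. The isoperimetric inequality then gives $f^{(n-1)/n}\le-Cf'$. So $f(R_1)=0$ for some $R_1$ independent of $R$. The minimum value is therefore the same for all $R\ge R_1$. ∎

## 3. Relaxed minimizers have finite mass

Let $\Omega,M,\Sigma$ be as in Theorem 2. Orient $M$ by its inner normal $\nu$, and take $T_0=\nu\,\mathcal H\llcorner\Sigma$. The regularity of $M$ enters through the following lemma.

**Lemma 5.** *For every $\kappa<2$ there is $\delta>0$ such that every bounded set $A$ of finite perimeter with $|A|\le\delta$ satisfies*
$$\kappa\,\mathcal A(M\cap A^{(1)})\le\mathcal A(\partial^*A).$$

*Proof.* Fix $\varepsilon>0$. There is $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ with
$$|X(x)\cdot\zeta|\le\Phi(x,\zeta)\ \text{ for all }x,\zeta,\qquad X\cdot\nu\ge(1-\varepsilon)\Phi(x,\nu)\ \text{ on }M.$$
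Indeed, near $x_0\in M$ take $1-\varepsilon/2$ times a supporting functional of $\Phi(x_0,\cdot)$ at $\nu(x_0)$. Then combine these vectors by a partition of unity.

Let $f=(2\cdot1_\Omega-1)1_A$. Its jump is $2$ on $M\cap A^{(1)}$ and has absolute value $1$ on $\partial^*A$. It has no other jumps. Hence
$$2(1-\varepsilon)\mathcal A(M\cap A^{(1)})-\mathcal A(\partial^*A)\le\int X\cdot dDf=-\int f\operatorname{div}X\le C_\varepsilon|A|.$$
By the isoperimetric inequality, $|A|\le C\delta^{1/n}\mathcal A(\partial^*A)$. Choose $\varepsilon$ small, and then $\delta$ small. ∎

**Proposition 6.** *If $u$ minimizes $\mathcal E$ among labellings, then*
$$\int_{J_u\cup M}(|u^+|+|u^-|)^q\,d\mathcal H<\infty\qquad\text{for }1\le q<\tfrac32.$$

*Proof.* **Step 1: relabellings.** Put
$$v=2u+1_\Omega .$$
This labelling is odd in $\Omega$ and even outside $\Omega$, and $J_v=J_u\cup M$. Let $\sigma=1$ on $\Sigma$, $\sigma=-1$ on $M\setminus\Sigma$, and $\sigma=0$ off $M$. On $J_v$ we have
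$$2\theta_u=v^+-v^-+\sigma. \tag{3}$$
Thus $J_v$ is the disjoint union of the film $E(u)$ and the set $W=M\setminus E(u)$. We call the points of $W$ *windows*. At a window, the two traces of $v$ are consecutive integers.

Let $g:\mathbb Z\to\mathbb Z$ preserve parity and fix $0$. Then $g\circ v=2u'+1_\Omega$ for a labelling $u'$. By (3), the film of $u'$ is
$$\{x\in J_v:\ g(v^+)-g(v^-)+\sigma\ne0\}.$$
We say that $g$ *erases* the points of $E(u)\setminus E(u')$ and *closes* the windows in $E(u')$. Minimality gives
$$\mathcal A(\text{points erased by }g)\le\mathcal A(\text{windows closed by }g). \tag{4}$$

For an integer $t\ge0$, call a label $j$ *large* if $|j|>t$, and *small* otherwise. Put $A_t=\{|v|>t\}$. Then $\partial^*A_t$ consists of the points of $J_v$ with exactly one large trace. Define
$$p_t=\mathcal A(\partial^*A_t),\qquad b_t=\mathcal A(W\cap\partial^*A_t),\qquad c_t=\mathcal A(W\cap A_t^{(1)}).$$
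The windows counted by $b_t$ are those whose traces have absolute values $t$ and $t+1$. Therefore
$$c_t=\sum_{s>t}b_s. \tag{5}$$

**Step 2: folding.** Consider the two intervals
$$I_0=\{-t-1,\dots,t+2\},\qquad I_1=\{-t-2,\dots,t+1\}.$$
Each has $2t+4$ elements. For $e\in\{0,1\}$ and $k\in\{0,\dots,t+1\}$, let $g_{e,k}$ fix every small label and send each large label $j$ to the element of $I_e$ congruent to $j+2k$ modulo $2t+4$. These $2t+4$ maps preserve parity and fix $0$. We count their effects.

- *A film point in $\partial^*A_t$ is erased by exactly two maps.* Suppose that $v^-$ is small and $v^+$ is large; the other case is symmetric. The point is erased exactly when $g(v^+)=v^--\sigma$. This integer lies in both $I_0$ and $I_1$, and by (3) it has the parity of $v^+$. So for each $e$, exactly one $k$ works.
- *A window with two large traces $j,j+1$ is closed by exactly one map.* We have $g_{e,k}(j+1)=g_{e,k}(j)+1$ unless $g_{e,k}(j)=\max I_e$. The two maxima have opposite parity, so this happens for exactly one pair $(e,k)$.
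- *A window with one large trace is closed by at most $2t+4$ maps.*
- *A window with two small traces is never closed.*

Summing (4) over all these maps gives $2(p_t-b_t)\le c_t+(2t+4)b_t$. That is,
$$p_t\le\tfrac12c_t+(t+3)b_t. \tag{6}$$

**Step 3: decay.** Fix $\alpha$ with $q<\alpha<3/2$. Since $|A_t|\to0$, Lemma 5 gives, for all large $t$,
$$(\alpha+\tfrac12)c_t\le(\alpha+\tfrac12)\,\mathcal A(M\cap A_t^{(1)})\le p_t. \tag{7}$$
Combining (5), (6) and (7), we obtain $\alpha c_t\le(t+3)(c_{t-1}-c_t)$. Hence
$$c_t\le\Big(1+\frac{\alpha}{t+3}\Big)^{-1}c_{t-1},$$
and so $c_t=O(t^{-\alpha})$. By (5),
$$\sum_{2^i<t\le2^{i+1}}t^qb_t\le2^{(i+1)q}c_{2^i}=O(2^{i(q-\alpha)}).$$
Thus $\sum t^qb_t$ and $\sum t^{q-1}c_t$ both converge. By (6),
$$\sum_{t\ge1}t^{q-1}p_t<\infty. \tag{8}$$

**Step 4: interfaces between two large labels.** Let $g$ fix the small labels and send each large label to $0$ or $1$, according to its parity. Off $M$, the two traces of $v$ have the same parity. So $g$ erases all of $(J_v\setminus M)\cap A_t^{(1)}$. The windows it closes have $\mathcal A$-measure at most $b_t+c_t$. By (4) and (7), for large $t$,
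$$\mathcal A\big(\{x\in J_v:\max|v^\pm|>t\}\big)\le p_t+(b_t+c_t)+\mathcal A(M\cap A_t^{(1)})\le4p_t.$$
Together with (8) and $\mathcal H(J_v)<\infty$, this gives $\int_{J_v}\max|v^\pm|^q\,d\mathcal H<\infty$. ∎

**Proof of Theorem 2.** Let $u$ be given by Proposition 4. By Proposition 6 and (F1), $u\in BV$. So $T=T_0+Du$ is a rectifiable current with the required boundary. Every competitor has the form $T_0+Du'$ for a labelling $u'$, so $T$ is a minimizer. Any other minimizer also comes from a minimizer of $\mathcal E$, and Proposition 6 gives the integrability of its multiplicity. ∎

**Proof of Theorem 1.** It suffices to write $[\![\Gamma]\!]=\partial[\![\Sigma]\!]$ with $\Sigma$ as in Theorem 2. This property is invariant under $C^1$ diffeomorphisms of $\mathbb R^n$, so by standard smoothing [15] we may assume that $\Gamma$ is smooth.

We use the usual construction of Seifert hypersurfaces (see [16, Chapter VIII]). The normal bundle of $\Gamma$ is trivial. The linking class in $H^1(\mathbb R^n\setminus\Gamma;\mathbb Z)$ is represented by a smooth map $\phi:\mathbb R^n\setminus\Gamma\to S^1$ that is constant near infinity and is the angular coordinate in a tubular neighbourhood of $\Gamma$.

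Choose antipodal regular values $\pm a$ different from $\phi(\infty)$. Let $\Omega$ be the preimage of the open half-circle between them that omits $\phi(\infty)$. Then $\Omega$ is bounded, and its boundary $\phi^{-1}(a)\cup\Gamma\cup\phi^{-1}(-a)$ is smooth. The two parts $\phi^{-1}(\pm a)$ have oriented boundaries $\Gamma$ and $-\Gamma$, in some order. Take $\Sigma$ to be the part with boundary $\Gamma$. ∎

## 4. Boundaries that force large mass

From now on size is Euclidean. For a cycle $B$, let $s(B)$ be the infimum of the sizes of its fillings. A *$\delta$-minimizer* is a filling of size at most $s(B)+\delta$. Define
$$\mu(B)=\sup_{\delta>0}\ \inf\{\mathbf M(T):T\text{ is a }\delta\text{-minimizer for }B\}.$$
If $\mu(B)=\infty$, then mass tends to infinity along every minimizing sequence, and no minimizer exists.

**Proposition 7.** *Let $m\ge2$ and $\Lambda>0$. There is an $(m-1)$-cycle $B$ in the unit ball of $\mathbb R^{m+1}$ with $\mathbf M(B)\le1$ and $\mu(B)>\Lambda$. If $m=2$, one can take $B$ to be the current of a closed curve of length at most $1$ in that ball.*

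The idea is that a fine wire mesh forces every almost minimizer to follow the walls of a long corridor. The corridor passes many times through a loop of high multiplicity, and each passage raises the multiplicity of its walls. This growth could be undone by a wall across the corridor, but that would cost too much size.

In this section $n=m+1$, and $c,C$ are positive constants depending only on $m$.

### 4.1. Forcing a flat wall

**Lemma 8.** *Let $F\subset\mathbb R^m$ be an open cube, let $O=F\times(-\rho,\rho)$, and let $\gamma>0$. There is $\varepsilon>0$ with the following property. Suppose that $T_0\llcorner O=\theta_0e_n\,\mathcal H\llcorner(F\times\{0\})$, where $\theta_0:F\to\mathbb Z$ takes each value on a set of measure at most $\varepsilon$. Then every labelling $u$ satisfies*
$$\mathcal H(E(u)\cap O)\ge\mathcal H(F)-\gamma.$$

*Proof.* We may assume that $\mathcal H(E(u)\cap O)\le\mathcal H(F)$. Then $\mathcal H(J_u\cap O)\le2\mathcal H(F)$. Let $V_1\ge V_2\ge\cdots$ be the volumes of the level sets of $u$ in $O$. The relative isoperimetric inequality gives $\sum_{j\ge2}V_j^{(n-1)/n}\le C_O$. Since $V_j\le|O|/j$, it follows that
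$$\sum_{j>J}V_j\le C_OJ^{-1/n}\qquad\text{for every }J\ge1.$$

Let $Y$ be the set of $y\in F$ for which $\{y\}\times(-\rho,\rho)$ misses $E(u)$. By (F2), for almost every $y\in Y$, the function $u$ is constant on each half of this segment, and the two constants differ by $-\theta_0(y)$. If both constants are among the $J$ most frequent labels, then $\theta_0(y)$ lies in a fixed set of at most $J^2$ integers. Therefore
$$\mathcal H(Y)\le J^2\varepsilon+C_O\rho^{-1}J^{-1/n}.$$
Choose $J$, and then $\varepsilon$, so that this is at most $\gamma$. By projection, $\mathcal H(E(u)\cap O)\ge\mathcal H(F\setminus Y)$. ∎

### 4.2. Forcing a long tube

For a tube we need an error bound that does not depend on its length. Fix $0<h<\eta<1/4$ and an integer $N\geq 1$, and put $\ell=Nh$. In the $(r,z)$-plane, let
$$\Pi=[1-\eta,1+\eta]\times[0,\ell],\qquad a_i=(1,ih)\quad(0\le i\le N).$$
For $G\subset\Pi$, put
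$$\lambda(G)=\mathcal H^{m-1}(S^{m-1})\int_Gr^{m-1}\,d\mathcal H^1 .$$
For rectifiable $G$, this is the area of the hypersurface obtained by rotating $G$ about the $z$-axis.

Call a compact set $G\subset\Pi$ *grounded* if each $a_i$ is joined to $\partial\Pi$ by a path in $G$. Let $\lambda_0$ be the infimum of $\lambda$ over grounded sets.

**Lemma 9.** *If $h/\eta$ is smaller than a constant depending only on $m$, then for every $N$ there is a compact set $G^*\subset\Pi$ in which all the $a_i$ are joined to each other by paths, and*
$$\lambda(G^*)\le\lambda_0+C\eta.$$

*Proof.* Choose a grounded set $G$ with $\lambda(G)\le\lambda_0+h$. We may assume that $G$ is a finite union of possibly degenerate arcs, each running from some $a_i$ to $\partial\Pi$.

We claim that $G$ misses the two sides $|r-1|=\eta$. Suppose that $o\in G$ lies on one of them. For $0<s<\eta$, put
$$f(s)=\mathcal H^1(G\cap U(o,s)),\qquad q(s)=\#(G\cap\partial U(o,s)).$$
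Since $o$ is joined in $G$ to some $a_i$, we have $q\ge1$. The coarea inequality gives $f'\ge q$ almost everywhere, and hence $f(s)\ge s$.

Replacing $G\cap U(o,s)$ by $\Pi\cap\partial U(o,s)$ gives a grounded set. Therefore
$$f(s)\le C\eta. \tag{9}$$

Alternatively, delete $G\cap U(o,s)$. The points $a_i$ that are no longer joined to $\partial\Pi$ lie in at most $q(s)$ path components. For each such component, take the least $i$ with $a_i$ in it, and add the segment $[a_{i-1},a_i]$. Here $i\ge1$, because $a_0\in\partial\Pi$. By induction on $i$, the resulting set is grounded. Thus, for almost every $s$,
$$f(s)\le Ch\,(q(s)+1)\le Chf'(s).$$
Since $f$ is nondecreasing, this gives $f(3\eta/4)\ge(\eta/2)e^{c\eta/h}$. This contradicts (9) when $h/\eta$ is small, and proves the claim.

So every $a_i$ is joined in $G$ to the top or bottom edge of $\Pi$. Add these two edges, at a cost of at most $C\eta$. At most two path components remain. If there are two, some segment $[a_{i-1},a_i]$ joins them. ∎

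### 4.3. The construction

The parameters are chosen in the following order. First come $\eta$ and $h$, which depend only on $m$ and satisfy Lemma 9; the value of $\eta$ is fixed in Step 3 of §4.4. Next comes a large integer $k$. Last comes a large multiple $N$ of $k$, with $\ell=Nh\ge4$.

**The corridor.** Tile $\mathbb R^{m+1}$ by cubes of side $4$. Index them by a *column* $y\in\mathbb Z^m$ and a *level* $j\in\mathbb Z$. Let $\Delta$ be the union of the horizontal faces between levels $0$ and $1$ in the columns $\{1,\dots,2k\}^m$.

Call a column *even* if it belongs to $(2\mathbb Z)^m$. Let $y_1,\dots,y_{k^m}$ be the even columns through $\Delta$. Choose distinct further even columns $y'_1,\dots,y'_{k^m-1}$. Since $m\ge2$, any two even columns can be joined by a self-avoiding lattice path in $\mathbb Z^m$ that meets no other even column.

Form a path of adjacent cubes as follows. For $j=1,\dots,k^m$, ascend column $y_j$ from level $-j$ to level $j$. If $j<k^m$, continue horizontally to $y_j'$, descend to level $-j-1$, and continue horizontally to $y_{j+1}$. The horizontal portions avoid all other even columns. This path is self-avoiding. It crosses $\Delta$ exactly $k^m$ times, always upwards, and its last cube is the highest.

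Choose coordinates $x=(x',z)$ with origin at the centre of the top face of the last cube, and put $r=|x'|$. Attach the cylinder
$$Z=\{r<1,\ 0<z<\ell\},\qquad\text{with lateral surface }L=\{r=1,\ 0\le z\le\ell\}.$$

On each cube of the path, let $w$ be the number of crossings of $\Delta$ made so far. Put $w=k^m$ on $Z$ and $w=0$ elsewhere. Define
$$T_1=Dw-e_n\,\mathcal H\llcorner\Delta .$$
This current vanishes on the faces between consecutive cubes of the path and on the base of $Z$. Its boundary is $\pm\partial[\![\Delta]\!]$, so $\mathbf M(\partial T_1)\le Ck^{m-1}$.

The support of $T_1$ is $K\cup L$, where $K$ is a finite union of flat pieces, on each of which $T_1$ has constant multiplicity. These pieces are certain lattice faces, the last top face with the base of $Z$ removed, and the lid of $Z$. All but the lid lie in $\{z\le0\}$. Apart from a translation of the lid, $K$ does not depend on $N$.

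We record one geometric property.

**(P)** For $1\le z\le\ell-1$, each of the points $(0,z)$ and $(2e_1,z)$ can be joined to infinity by a path that stays at distance at least $1$ from $K\cup L$.

From the second point, move horizontally outwards. From the first, descend the axis, follow the centres of the cubes backwards, and then descend column $y_1$ forever.

**The mesh.** Let
$$V=\{|r-1|<\eta,\ 0<z<\ell\}.$$
Then $\mathcal H(K\cap\overline V)\le C\eta$. Choose finitely many open $m$-cubes $F_j$, with disjoint closures contained in the relative interiors of the pieces of $K$ and disjoint from $\overline V$, such that
$$\sum_j\mathcal H(F_j)\ge\mathcal H(K)-C\eta.$$
Thicken them to boxes $O_j$ as in Lemma 8. Take $\rho<\eta$ so small that the boxes are disjoint, miss $V$, and satisfy $O_j\cap(K\cup L)=F_j$. Choose $\varepsilon$ so that Lemma 8 applies in every box, with errors $\gamma$ whose sum is at most $\eta$. These choices do not depend on $N$.

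Define a current $T_2$ on $K\cup L$ as follows.

- Cut each flat piece of $K$ by parallel hyperplanes into finitely many parts of area at most $\varepsilon$, and give these parts distinct integer multiplicities.
- Orient $L$ by its inner normal, and give the band $ih<z<(i+1)h$ multiplicity $i$, for $0\le i<N$.

Finally, put
$$Q=(N/k)^{m-1},\qquad T_0=QT_1+T_2,\qquad B=\partial T_0.$$
Inside $V$, the cycle $B$ consists of the spheres $\{r=1,\ z=ih\}$, $0<i<N$, all with multiplicity one and the same orientation. If $N$ is large enough in terms of $k$, then
$$\mathbf M(B)\le CQk^{m-1}+CN+C_k\le CN^{m-1},\qquad \operatorname{spt}B\subset U_{CN}. \tag{10}$$

If $m=2$, then $B$ is a finite sum of closed piecewise smooth curves of total length at most $CN$. They can be connected by segments of total length at most $\ell+C_k$. Traversing each added segment in both directions, we see that $B$ is the current of one closed curve of length at most $CN$.

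### 4.4. Proof of Proposition 7

**Step 1: an upper bound for $s(B)$.** The current $T_0\llcorner L$ is obtained by rotating an integer combination of the segments $[a_i,a_{i+1}]$. Replace each segment by an arc in $G^*$ with the same endpoints. This leaves the boundary unchanged, so
$$s(B)\le\mathcal H(K)+\lambda_0+C\eta. \tag{11}$$

**Step 2: a lower bound near the walls.** Let $T=T_0+Du$ be any filling of $B$, and let $E=E(u)$. Lemma 8 gives
$$\sum_j\mathcal H(E\cap O_j)\ge\mathcal H(K)-C\eta. \tag{12}$$
We claim also that
$$\mathcal H(E\cap V)\ge\lambda_0. \tag{13}$$

Choose $r_0\in(1/4,1/2)$ such that $T\llcorner\{r>r_0\}$ is integral, and slice this current by the map $x\mapsto x'/|x'|\in S^{m-1}$ [12, 4.3]. For almost every $\omega\in S^{m-1}$, the slice is an integral $1$-current carried by $E_\omega=\{(r,z):(r\omega,z)\in E\}$. Its boundary in the interior of $\Pi$ is $\pm\sum_{0<i<N}\delta_{a_i}$.

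An integral $1$-current is a sum of simple arcs and loops, with no cancellation of mass or boundary mass [12, 4.2.25]. All the $a_i$ occur with the same sign. So an arc with one endpoint at $a_i$ has its other endpoint outside the interior of $\Pi$. Stop each such arc at its first contact with $\partial\Pi$. Together with $a_0$ and $a_N$, these arcs form a grounded set. Hence $\lambda(E_\omega\cap\operatorname{int}\Pi)\ge\lambda_0$.

The Jacobian of the slicing map along $E$ is at most $r^{1-m}$. The coarea formula therefore gives
$$\mathcal H(E\cap V)\ge\int_{S^{m-1}}\int_{E_\omega\cap\operatorname{int}\Pi}r^{m-1}\,d\mathcal H^1\,d\omega\ge\lambda_0,$$
which is (13).

**Step 3: there is no wall across the corridor.** Now let $T$ be an $\eta$-minimizer. By (11), (12) and (13), the part of $E$ outside $V\cup\bigcup_jO_j$ has area at most $C\eta$. This constant does not depend on $h$, $k$ or $N$. Consequently,
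$$\mathcal H\big(J_u\cap U(x,\tfrac12)\big)\le C\eta\qquad\text{whenever }\operatorname{dist}(x,K\cup L)\ge1.$$

If no level set of $u$ occupies more than $3/4$ of $U(x,\frac12)$, then summing the relative isoperimetric inequality over the level sets gives $\mathcal H(J_u\cap U(x,\frac12))\ge c$. Fix $\eta$ so small that $C\eta<c$. Then each of these balls has a *dominant label*, which occupies more than $3/4$ of it.

The dominant label is locally constant in $x$, and it is $0$ near infinity. By (P), it is $0$ at $(0,z)$ and at $(2e_1,z)$ for all $1\le z\le\ell-1$.

**Step 4: the mass.** In the slab $0<z<\ell$ we have $T=Df+T_2$, where $f=u+Qw$. Let $j$ be an integer with $1\le j\le\ell-1$. By Step 3, $f=Qk^m$ on most of $U((0,j),\frac12)$, and $f=0$ on most of $U((2e_1,j),\frac12)$. The Poincaré inequality gives
$$|Df|\big(\{r<3,\ |z-j|<\tfrac12\}\big)\ge cQk^m=ckN^{m-1}.$$
There are at least $\ell/2$ such disjoint cylinders, and the mass of $T_2$ in the slab is at most $CN\ell$. Hence every $\eta$-minimizer satisfies
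$$\mathbf M(T)\ge ckN^{m-1}\ell-CN\ell\ge(ck-C)\,hN^m .$$

Rescale by $1/(CN)$. By (10), the rescaled cycle lies in the unit ball and has mass at most $1$. When $m=2$, the associated curve likewise lies in the unit ball and has length at most $1$. Since $h$ depends only on $m$, the rescaled cycle has $\mu\ge ck-C$. Take $k$ large. ∎

## 5. Generic nonexistence

Fix $2\le m<n$. Proposition 7 also holds in $\mathbb R^n$. Indeed, orthogonal projection onto $\mathbb R^{m+1}$ fixes $B$ and increases neither size nor mass, so it maps $\delta$-minimizers to $\delta$-minimizers.

**Lemma 10.** *The function $\mu$ is lower semicontinuous with respect to $d$.*

*Proof.* Suppose that $B-B'=\partial R$ with $\mathbf M(R)<\delta$. Since $\mathbf S(R)\le\mathbf M(R)$, we have $|s(B)-s(B')|<\delta$. If $T'$ is a $\delta$-minimizer for $B'$, then $T'+R$ is a $3\delta$-minimizer for $B$. Therefore
$$\mu(B')\ge\inf\{\mathbf M(T):T\text{ is a }3\delta\text{-minimizer for }B\}-\delta .$$
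Let $\delta\to0$. ∎

**Lemma 11.** *Let $B$ be an $(m-1)$-cycle, let $p$ lie outside the convex hull of $\operatorname{spt}B$, and let $\varepsilon,\Lambda>0$. There is a cycle $B'$ in $U(p,\varepsilon)$ with $\mathbf M(B')\le\varepsilon$ and $\mu(B+B')>\Lambda$. If $m=2$, one can take $B'$ to be the current of a closed curve of length at most $\varepsilon$ in $U(p,\varepsilon)$.*

*Proof.* Let $\pi_1$ be the nearest-point projection onto the convex hull of $\operatorname{spt}B\cup\{p\}$. By strict separation, $\pi_1^{-1}(p)$ is a cone with vertex $p$ and nonempty interior. Choose a ball $O=U(x,2\rho)$ inside this cone and inside $U(p,\varepsilon)$, with $\rho<\min(\varepsilon,1)$. Note that $O$ misses $\operatorname{spt}B$.

By Proposition 7 and scaling, there is a cycle $B'$ in $U(x,\rho)$ with the required mass or length, and with $\mu(B')>\Lambda$. Define
$$\pi_2(x+t\omega)=x+\max\{0,\min(t,2\rho-t)\}\,\omega\qquad(t\ge0,\ |\omega|=1).$$
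Both $\pi_1$ and $\pi_2$ are $1$-Lipschitz. The map $\pi_1$ fixes $\operatorname{spt}B$ and is constant on $O$. The map $\pi_2$ fixes $\operatorname{spt}B'$ and is constant off $O$.

Let $T$ be a filling of $B+B'$, carried by $E$. Since $m-1\ge1$, the currents $\pi_{1\#}T$ and $\pi_{2\#}T$ are fillings of $B$ and $B'$ respectively. Thus
$$s(B)+\mathbf S(\pi_{2\#}T)\le\mathcal H^m(E\setminus O)+\mathcal H^m(E\cap O)=\mathbf S(T).$$
Also $s(B+B')\le s(B)+s(B')$. So $\pi_{2\#}$ maps $\delta$-minimizers for $B+B'$ to $\delta$-minimizers for $B'$, without increasing mass. Hence $\mu(B+B')\ge\mu(B')>\Lambda$. ∎

**Proof of Theorem 3.** (a) The space $\mathcal Z_{m,n}$ is compact, by the Federer–Fleming compactness theorem [12, 4.2.17] and the cone construction. By Lemma 10, each set $\{\mu>j\}$ is open.

Each such set is also dense. Given $B$, contract it slightly towards the origin. This changes it little in the distance $d$, makes its mass less than $1$, and moves its support into a smaller ball. Now add a cycle from Lemma 11, with $p$ in the remaining annulus. By Baire's theorem, $\{\mu=\infty\}$ is a dense $G_\delta$ set.

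(b) Write $[\![\gamma]\!]$ for the current of $\gamma\in\mathcal X_n$. The straight-line homotopy gives $d([\![\gamma]\!],[\![\gamma']\!])\le\|\gamma-\gamma'\|_\infty$. So each set $\{\gamma:\mu([\![\gamma]\!])>j\}$ is open.

To see that it is dense, fix $\gamma$ and a small $\tau>0$. Let $q$ be a point of the curve with largest first coordinate. Contract the curve towards $q$ by the factor $1-\tau$, and traverse it in time $1-\tau$. Apply Lemma 11 with $p=q+(\tau/8)e_1$, $\varepsilon=\tau/8$ and $\Lambda=j$. Use the spare time $\tau$ to travel from $q$ to the new loop, go around it, and return along the same segment. The resulting element of $\mathcal X_n$ is within $C\tau$ of $\gamma$, and its current has $\mu>j$.

Finally, the set
$$\{\gamma:\ \gamma(s)\ne\gamma(t)\text{ whenever }\operatorname{dist}(s,t)\ge1/j\}$$
is open. It is dense because $n\ge3$: contract the curve slightly, inscribe a fine polygon, and move its vertices into general position. Intersecting both families of open dense sets proves (b). ∎

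Smooth embedded curves are dense in $\mathcal X_3$. Theorem 1 and the proof of (b) therefore also show that there are smooth Jordan curves of length at most $1$ whose size minimizers exist but have arbitrarily large mass. So the mass of the minimizer in Theorem 1 admits no bound in terms of the mass of its boundary.
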